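# Linear inviscid damping at the sharp rate for steady Euler flows without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the velocity in the linearized two-dimensional Euler equation is damped at exactly the rate $1/t$ around a general class of steady flows. The flow need not be symmetric or close to a symmetric one, and it may have curved walls, elliptic vortex cores and separatrices. For the Arnold-stable flows in this class no spectral hypothesis is needed: there are only finitely many undamped oscillations, and the rest of the solution converges to a steady state.

## 1. Introduction

### 1.1 Setting and result

Let $M$ be a flat torus, or the closure of a smooth bounded domain in the plane or in a flat cylinder. Let $\psi\in C^\infty(M)$ be locally constant on $\partial M$, with $\nabla\Delta\psi=V\nabla\psi$ for a smooth function $V$. For example, $V=f'(\psi)$ if $\Delta\psi=f(\psi)$. Then $u=\nabla^\perp\psi$ is a steady Euler flow and $u\cdot\nabla V=0$.

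The linearized equation for a perturbation $v=\nabla^\perp\phi$ is
$$\partial_tw+iL(w-V\phi)=0,\qquad w=\Delta\phi,\qquad L=-iu\cdot\nabla, \tag{1}$$
with constant circulation along each boundary component (*wall*). Stream functions belong to
$$\mathcal H=\{\phi\in H^1(M):\phi\text{ is locally constant on }\partial M\}/\mathbb C,\qquad \|\phi\|=\|\nabla\phi\|_{L^2}.$$

Write $(\cdot,\cdot)$ for the $L^2$ product. Let $\Pi$ be the orthogonal projection onto $E=(\ker L)^\perp$, the functions with zero mean on streamlines. Define $G:E\to\mathcal H\cap H^2$ by $(\nabla Gw,\nabla g)=(w,g)$ for $g\in\mathcal H$. Solutions with $w\in E$ and zero circulations satisfy
$$\phi=-Gw,\qquad i\partial_tw=\mathcal Lw,\qquad \mathcal L=L(1+VG).$$

We make two geometric assumptions.

**(H1)** $\psi$ is a Morse function with no critical point on $\partial M$.

Its interior extrema are *centres*, and the level components through its saddles are *separatrices*. Removing these leaves finitely many annuli (*cells*), filled by orbits of period $T$ and frequency $\Omega=2\pi/T$.

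**(H2)** $d\Omega/d\psi\ne0$ in each cell, up to and including walls and centres.

On the streamline enclosing area $\pi r^2$ around a centre, $\Omega=\Omega_0+\Omega_1r^2+O(r^4)$. Put
$$\kappa=V(\text{centre})\,\Omega_0/\Omega_1 .$$
For a radial vortex, $\kappa=8$.

For $\operatorname{Im}z>0$ define the Rayleigh form
$$R_z(f,g)=(\nabla f,\nabla g)+W_z(f,g),\qquad W_z(f,g)=(VL(L-z)^{-1}f,g). \tag{2}$$
We also regard these forms as operators on $\mathcal H$. Lemma 1 extends them to real $z$. A *mode* is a nonzero $\phi\in\mathcal H$ with $R_z\phi=0$ for some $z$ with $\operatorname{Im}z\ge0$.

**Theorem.** *Assume (H1), (H2) and one of the following.*

**(A)** *$\kappa>-1$ at every centre, and there are no modes.*

**(B)** *$\kappa>3$ at every centre, and the flow is Arnold-stable: $V$ has no zero, and $Q(w)=\int V^{-1}|w|^2+\|Gw\|^2$ is positive or negative definite on $E$.*

*In case (B), $\mathcal L$ has finitely many eigenvalues $\lambda_1,\dots,\lambda_n$, counted with multiplicity, all real and nonzero. In case (A) put $n=0$.*

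*For every solution with $v(0)\in H^2$ there are a steady solution $v_\infty$ and solutions $e^{-i\lambda_lt}v_l$ of (1) such that*
$$\tilde v(t)=v(t)-v_\infty-\sum_{l=1}^n e^{-i\lambda_lt}v_l$$
*has the following properties for $t\ge0$.*

1. *If $v(0)\in H^3$, then $\|\tilde v(t)\|_{L^2}\le C(1+t)^{-1}\|v(0)\|_{H^3}$.*
2. *In general, $\|\tilde v(t)\|_{L^2}\le C(1+t)^{-1}\log^5(2+t)\,\|v(0)\|_{H^2}$.*
3. *The vorticity scatters: $e^{itL}\operatorname{curl}\tilde v(t)$ converges in $L^2$.*
4. *Unless $\tilde v\equiv0$, we have $\liminf_{t\to\infty}t\|\tilde v(t)\|_{L^2}>0$.*

Section 8 verifies the hypotheses for Kelvin–Stuart cat's eyes, Taylor–Green vortices in rectangles, and vortices in domains with no symmetry.

### 1.2 Previous results and what is new

Sharp linear damping is known for shear flows (Zillinger [Z], Wei–Zhang–Zhao [WZZ], Beekie–Chen–Jia [BCJ]) and radial vortices (Bedrossian–Coti Zelati–Vicol [BCV]). In those settings the equation splits into one-dimensional problems. For general stable flows, Lin–Zeng [LZ] obtained damping in time average, without a rate; see also Lin–Xu [LX].

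Very recently, Dahne and Jia [DJ] proved the first rates around a genuinely two-dimensional flow. They obtained optimal damping and vorticity depletion for the flow $\psi=\cos x+\cos y$ on the square torus.

To my knowledge, the theorem above is the first to give any rate for a general class of non-symmetric flows, and its rate is optimal. It concerns the energy norm. It does not recover the finer estimates known in special cases, such as depletion rates, and it does not treat the zero modes that occur in [DJ].

### 1.3 Method

We adapt the scheme of Komech and Kopylova [KK] for the magnetic Klein–Gordon equation. They keep the first-order term in the reference dynamics and control that dynamics up to infinite energy by a dilation commutator and minimal escape velocity estimates [HSS]. They then add the remaining term by a finite Born expansion, and treat thresholds separately as in [JK].

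Our reference dynamics is $e^{-itL}$, and the commutator is $[\Omega\partial_\Omega,L]=L$. Conjugate operators were applied to shear flows in [GNRS], and action–angle mixing estimates for passive scalars appear in [BCM].

Two further points are essential. The threshold problem at an elliptic centre reduces exactly to a radial one (Lemma 2). Also, the Biot–Savart operator mixes all angular harmonics, but at resonant time frequencies it preserves the direction of escape (Section 6).

Throughout, $c,C>0$ may change from line to line, $\langle t\rangle=1+|t|$, and $\lg t=\log(2+|t|)$.

## 2. The reference dynamics

### 2.1 Coordinates

In each cell choose an angle $\theta$ with $L=-i\Omega\partial_\theta$. Write $\Pi_kf=f_ke^{ik\theta}$ for the Fourier components. Sums over $k$ omit $k=0$.

We use the isochore Morse lemma [CV]. It gives smooth coordinates near a nondegenerate critical point in which $\psi$, minus its critical value, equals $\pm|x|^2$ or $x_1x_2$, and the area density is a smooth function of this quadratic form.

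Near a centre, a further radial change of variable gives a smooth chart with polar coordinates $(r,\theta)$ in which
$$\Omega=\Omega_0+\Omega_1r^2,\qquad (\nabla f,\nabla g)=\int a(x)\nabla f\cdot\nabla\bar g\,dx,\qquad \det a=1. \tag{3}$$
The area density is smooth, radial, and equal to $1$ at the origin. The identity $\det a=1$ holds in any chart in dimension two.

Near a separatrix let $h=|\psi-\psi_{\rm sep}|$. In a saddle chart the flow is $(x_1e^{b\tau},x_2e^{-b\tau})$, with $b=b(h)\ne0$ smooth. Between saddle charts the motion takes bounded time and is smooth in $h$. Hence
$$T=c_1(h)\log(1/h)+c_2(h),\qquad c_1,c_2\text{ smooth},\quad c_1(0)>0.$$
The entrance times into the charts, measured from a fixed transversal $\theta=0$, are also smooth combinations of $1$ and $\log h$. It follows that $h\partial_hT\to-c_1(0)$, and that each derivative of the position with respect to $(T,\theta)$ is bounded by a power of $T$. The area element is $\Omega^{-1}dh\,d\theta$.

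Cover the cells by invariant annuli $A_j$ (*blocks*), and let $\delta_j$ be the length of $\Omega(A_j)$. We suppress the finite index that distinguishes different centres and separatrix ends.

| Type | Block | $\delta_j$ | Area |
|---|---|---|---|
| regular | finitely many, including those at walls; $j=0$ | $\sim1$ | $\sim1$ |
| centre | $2^{-j-1}\le r\le2^{-j+1}$ | $\sim4^{-j}$ | $\sim4^{-j}$ |
| separatrix | $j-1\le T\le j+1$ | $\sim j^{-2}$ | $\lesssim e^{-cj}$ |

On $A_j$ write $\Omega=\min_{A_j}\Omega+\delta_j\sigma$ with $\sigma\in[0,1]$. The area element is $|A_j|m_j(\sigma)\,d\sigma\,d\theta$ with $m_j\sim1$. Let $\chi_j(\sigma)\ge0$ be a subordinate partition of unity. The functions $m_j,\chi_j,V$ are uniformly $C^1$ in $\sigma$.

Put
$$n_{jk}(f)^2=|A_j|\int_0^1\big(k^2|f_k|^2+|\partial_\sigma f_k|^2\big)d\sigma,\qquad N_j(f)^2=\sum_kn_{jk}(f)^2 .$$
Fix $C_0$ large and $c_0>0$ small. Call $f\in L^2$ *admissible* if
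$$\|f\|_{\rm ad}=\Big(\sum_{\rm regular,\ centre}\delta_j^{-1}N_j(f)^2\Big)^{1/2}+\sup_{\rm separatrix}\Big(j^{-C_0}N_j(f)+e^{c_0j}\|\Pi f\|_{L^2(A_j)}\Big)<\infty .$$
The coordinate bounds and the embedding $H^1\subset L^4$ give $\|f\|_{\rm ad}\lesssim\|\nabla f\|_{L^2}$.

Call $f$ *strongly admissible* if, in addition, $\|\Pi f\|_{H^2(A_j)}\lesssim2^{Cj}$, and $r^{-\gamma}\nabla\Pi f\in L^2$ near the centres for some $\gamma>0$. Functions in $H^2(M)$ are strongly admissible. Both classes are preserved by $\Pi$ and by multiplication by $V$.

### 2.2 Propagation estimates

**Lemma 1.** *Let $\|f\|_{\rm ad},\|g\|_{\rm ad}\le1$. Then $|(e^{-itL}\Pi f,g)|\lesssim\langle t\rangle^{-1}$.*

*If also $f\in\mathcal H$, then $|(e^{-itL}LVf,g)|\lesssim\langle t\rangle^{-1}$, and $W_z(f,g)$ extends continuously to $\operatorname{Im}z\ge0$. With norms denoting suprema over such $f,g$,*
$$\|W_z\|\lesssim\langle z\rangle^{-3/4},\qquad \int_{\mathbb R}\|\partial_zW_{\lambda+i\epsilon}\|^2d\lambda\lesssim\epsilon^{-1}\lg^2(1/\epsilon)\quad(0<\epsilon\le1). \tag{4}$$

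*Proof.* Let $f\in\mathcal H$. Then $W_z(f,g)=\sum_{j,k}I_{jk}(z)$, where
$$I_{jk}(z)=\int_0^1\frac{kp_{jk}}{k\Omega-z}\,d\sigma,\qquad p_{jk}=2\pi|A_j|m_j\chi_jV\Omega f_k\bar g_k . \tag{5}$$
Since $f_k=0$ on walls, $p=p_{jk}$ lies in $H^1_0(0,1)$. Define $d_{jk}$ by
$$\delta_jd_{jk}=k^2\|p\|_1+|k|\|p'\|_1+|k|^{1/2}\|p'\|_2 .$$
Put $a_{jk}(f)=|A_j|^{1/2}\|f_k\|_2\le n_{jk}(f)/|k|$. The inequality $\|f_k\|_\infty^2\lesssim\|f_k\|_2\|f_k\|_{H^1}$ gives
$$\delta_jd_{jk}\lesssim\big(|k|a_{jk}(f)n_{jk}(f)\big)^{1/2}n_{jk}(g)+(f\leftrightarrow g)\lesssim n_{jk}(f)n_{jk}(g).$$
On separatrix blocks this yields $\sum_kd_{jk}\lesssim j^C$ and $\sum_k|k|^{-1/2}d_{jk}\lesssim e^{-cj}$. By Cauchy–Schwarz,
$$\sum_{\rm regular,\ centre}\sum_kd_{jk}\lesssim1,\qquad \sum_k|k|^{-1/4}d_{jk}\lesssim e^{-cj}\ \text{ on separatrix blocks}. \tag{6}$$

The terms of $(e^{-itL}LVf,g)$ are $\int ke^{-itk\Omega}p\,d\sigma$. One integration by parts bounds them by
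$$C\langle t\rangle^{-1}\big(|k|\|p\|_1+\delta_j^{-1}\|p'\|_1\big)\lesssim\langle t\rangle^{-1}d_{jk}/|k|, \tag{7}$$
which is summable. For $(e^{-itL}\Pi f,g)$, omit the factor $kV\Omega$. Wall terms may then occur, and they are controlled by $\|p\|_\infty\le\|p\|_1+\|p'\|_1$.

Let $D=\operatorname{dist}(z,k\Omega(A_j))$. The Cauchy integral of $p$ is bounded by the $L^1$ norm of its Fourier transform and is continuous up to the real axis. Using $\|p\|_2^2\le\|p\|_1\|p'\|_1$, we get
$$|I_{jk}|\lesssim\delta_j^{-1}\|p\|_2^{1/2}\|p'\|_2^{1/2}\lesssim\frac{d_{jk}}{|k|},\qquad |I_{jk}|\le\frac{\delta_jd_{jk}}{|k|D}. \tag{8}$$
Since $\Omega$ is bounded, either $|k|\gtrsim\langle z\rangle$ or $D\gtrsim\langle z\rangle$. So (6) and (8) give the continuity and the first bound in (4).

Next, $I_{jk}'=\delta_j^{-1}\int p'(k\Omega-z)^{-1}d\sigma$. For $z=\lambda+i\epsilon$, Cauchy–Schwarz gives
$$|I'_{jk}|^2\lesssim\frac{d_{jk}^2}{|k|}\min\Big(\frac1{|k|\delta_j\epsilon},\frac1{D^2}\Big).$$
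The terms with $D\gtrsim\langle z\rangle$ sum to $O(\langle z\rangle^{-1})$. The other regular and separatrix terms sum to $O(\epsilon^{-1/2}\langle z\rangle^{-3/4})$. On a centre block, $D\ge\epsilon$ and $|k|\delta_j+D\gtrsim|z-k\Omega_0|$, so the minimum is $O(\epsilon^{-1}|z-k\Omega_0|^{-1})$.

Let $\Theta(z)$ be the smaller of $1$ and the distance from $z$ to the set of *thresholds* $k\Omega_0$. We have shown that
$$\|\partial_zW_z\|^2\lesssim\big(\epsilon\langle\lambda\rangle\Theta(z)\big)^{-1}.$$
Integrate this over $|\lambda|\le\epsilon^{-2}$. For larger $|\lambda|$, use Cauchy's estimate $\|\partial_zW_z\|\lesssim\epsilon^{-1}\langle\lambda\rangle^{-3/4}$. ∎

## 3. Thresholds and compactness

At a threshold, $W_z$ contains an inverse-square potential and need not be compact. The following model describes this part. Here $\dot H^1(\mathbb R^2)$ is taken modulo constants.

**Lemma 2.** *Let $a_0$ be a constant positive symmetric matrix with $\det a_0=1$. Let $k\ne0$ and $\kappa>-1$. Then*
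$$P_\mu=-\nabla\cdot a_0\nabla+\kappa(r^2-\mu)^{-1}\Pi_k:\dot H^1\to\dot H^{-1}$$
*and its inverse are bounded uniformly in $\mu\in\mathbb C$. For $\mu>0$ either boundary value may be taken.*

*If $0\le s+1<\nu:=\sqrt{k^2+\kappa}$, then $\nabla^2P_0^{-1}$ and $r^{-2}\Pi_kP_0^{-1}$ are bounded on $\dot H^{-1}\cap\dot H^s$.*

*Proof.* First consider $H_\mu=-\Delta+\kappa(r^2-\mu)^{-1}$ on the $k$th harmonic. We may assume $\kappa\neq0$. In the variable $\tau=\log r$, its form is that of
$$-\partial_\tau^2+k^2+\kappa U_\mu\quad\text{on }H^1(\mathbb R),\qquad U_\mu=e^{2\tau}/(e^{2\tau}-\mu).$$
For $\mu\le0$ this is coercive. By scaling it remains to treat $|\mu|=1$.

The difference $U_\mu-U_{-1}$ decays exponentially and has at worst a Cauchy singularity at $\tau=0$. As a map $H^1\to H^{-1}$ it is therefore compact, and norm continuous in $\arg\mu\in[0,2\pi]$. So it suffices to prove injectivity.

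Let $H_\mu f=0$ and take the imaginary part of the form. For nonreal $\mu$ this gives $f=0$. For $\mu=1\pm i0$ it gives $f(0)=0$, so $U_1f\in L^2$ and $f\in H^2$. For $\tau>0$,
$$0<U_1=1+(e^{2\tau}-1)^{-1}\le1+(4\tau^2)^{-1}.$$
Test the equation with $1_{\tau>0}f$. Hardy's inequality and $\kappa>-1$ give $f=0$ for $\tau>0$. Thus $f(0)=f'(0)=0$, and $|f''|\lesssim|f/\tau|$ near zero. Hence $\sup_{[-\delta,0]}|f'|\lesssim\delta\sup_{[-\delta,0]}|f'|$. So $f$ vanishes near zero, and therefore everywhere.

Now let $G_0=(-\nabla\cdot a_0\nabla)^{-1}$. The projection $\Pi_k$ commutes with the Fourier transform, and the mean of $(a_0\xi\cdot\xi)^{-1}$ over the unit circle is $(\det a_0)^{-1/2}=1$. Therefore
$$\Pi_kG_0\Pi_k=(-\Delta)^{-1}\Pi_k .$$
Consequently $P_\mu\phi=h$ is equivalent to
$$f=H_\mu^{-1}\Pi_k(-\Delta)G_0h,\qquad \phi=G_0\big(h-\kappa(r^2-\mu)^{-1}f\big),$$
where $f=\Pi_k\phi$. This proves the first claim.

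For the second, $(-\Delta)G_0$ is a bounded Fourier multiplier, and on the $k$th harmonic
$$r^{-2}H_0^{-1}h=\frac1{2\nu}\int_{\mathbb R} e^{-2\tau-\nu|\tau|}h(e^{-\tau}\cdot)\,d\tau .$$
The dilation has norm $e^{(1-s)\tau}$ on $\dot H^s$, so the integral converges when $|s+1|<\nu$. ∎

**Lemma 3.** *Assume $\kappa>-1$ at every centre. Suppose $\operatorname{Im}z_m\ge0$, $\|\phi_m\|=1$ and $\|R_{z_m}\phi_m\|\to0$. Along a subsequence, $z_m\to z$ and $\phi_m$ converges weakly to a mode $\phi\neq0$ at $z$. Moreover, $W_{z_m}(\phi_m,g)\to W_z(\phi,g)$ for every admissible $g$.*

*Proof.* By (4), $z_m$ is bounded. Pass to a subsequence with $z_m\to z$ and $\phi_m\rightharpoonup\phi$. Each term of (5) converges, by (8) and Rellich's theorem. For fixed $g$ the tails of the series are uniformly small, by the estimates leading to (6). This proves the last assertion and $R_z\phi=0$.

Suppose that $\phi=0$. Call a term of (5) *critical* if its block belongs to a centre with $k\Omega_0=z$. Uniformly for $g$ in the unit ball of $\mathcal H$, the following hold.

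- Each single term tends to zero, by (8) and Rellich's theorem.
- The terms with large $|k|$, and the separatrix terms with large $j$, have small sum, by (6).
- For bounded $k$, the noncritical centre terms with large $j$ have small sum, by the second bound in (8).

So the sum of all noncritical terms is $o(1)\|g\|$.

Fix a centre with $k\Omega_0=z$, and a radial cutoff $\chi$ supported in $r<r_0$ and equal to $1$ near the centre. There the critical terms have the form
$$\int q(r)(r^2-\mu_m)^{-1}\Pi_k\phi_m\,\bar g\,dx,\qquad \mu_m=(z_m/k-\Omega_0)/\Omega_1,$$
with $q$ smooth and $q(0)=\kappa$.

Test $R_{z_m}\phi_m$ with $\chi g$, where $g\in\dot H^1(\mathbb R^2)$. Normalize $g$ and $\phi_m$ to have mean zero on the disc. The commutator with $\chi$ is $o(1)$ by compactness. Replacing $a$ by $a(0)$ and $q$ by $\kappa$ costs $O(r_0)$. Thus
$$\|P_{\mu_m}(\chi\phi_m)\|_{\dot H^{-1}}\le Cr_0\|\chi\phi_m\|_{\dot H^1}+o(1).$$
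For small $r_0$, Lemma 2 gives $\chi\phi_m\to0$ in $\dot H^1$. So the critical terms also tend to zero. Then $W_{z_m}\phi_m\to0$, hence $\phi_m\to0$, a contradiction. ∎

## 4. Arnold-stable flows

In case (B) put $S=V^{-1}+\Pi G$ on $E$, so that $Q(w,w')=(w,Sw')$ and $\mathcal L=LVS$. Since $\Pi G$ is compact and $Q$ is definite, $|Q(w)|\sim\|w\|_{L^2}^2$. The operator $\mathcal L$ is self-adjoint for $\pm Q$.

**Lemma 4.** *In case (B), modes occur only at real $\lambda\ne0$. They are exactly the functions $\phi=-Ge$ with $\mathcal Le=\lambda e$ and $e\neq0$. The functions $e$ and $Se$ are strongly admissible, and*
$$(Se)_k=\frac{\lambda\phi_k}{k\Omega-\lambda},\qquad W_\lambda(\phi,g)=(e,g)\quad\text{for admissible }g.$$

*Proof.* If $\mathcal Le=\lambda e$ and $\phi=-Ge$, then
$$VL(L-z)^{-1}\phi=(L-\lambda)(L-z)^{-1}e\to e\qquad\text{as }z=\lambda+i\epsilon\to\lambda,$$
because $L$ has no eigenvalue on $E$ by (H2). So $\phi$ is a mode.

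Conversely, let $\phi$ be a mode at $z$. If $z\notin\mathbb R$, then $VL(L-z)^{-1}\phi$ is an eigenfunction of $\mathcal L$ with eigenvalue $z$, which is impossible. If $z=0$, then $e=V\Pi\phi$ satisfies $\phi=-Ge$ and $Se=0$, which is also impossible.

Let $z=\lambda\ne0$ be real. In $\operatorname{Im}W_\lambda(\phi,\phi)=0$, all the Plemelj terms have the sign of $\lambda V$. Hence $\phi_k=0$ on every streamline where $k\Omega=\lambda$. Define
$$\eta=\sum_k\frac{\Pi_k\phi}{k\Omega-\lambda},\qquad e=V(\Pi\phi+\lambda\eta).$$
Let $A_j^*$ be the union of $A_j$ and its neighbours. Hardy's inequality in $\sigma$ gives
$$\|\eta_k\|_{H^m_\sigma(A_j)}\le C_{m,\lambda}(|k|\delta_j)^{-1}\|\phi_k\|_{H^{m+1}_\sigma(A_j^*)}. \tag{9}$$

*Away from the centres.* On separatrix blocks, (9) gives $\|\eta\|_{L^2(A_j)}\lesssim j^C\|\phi\|_{H^1(A_j^*)}$. Since $|A_j|\lesssim e^{-cj}$, we have $e\in L^{4/3}$, and $\Delta\phi=e$ holds across the separatrices. Hence $\phi\in W^{2,4/3}\subset W^{1,4}$.

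The same inequality now gives $\|\eta\|_{L^2(A_j)}\lesssim e^{-cj}$, so $\phi\in H^2$. Then (9) with $m=0,1$ gives $N_j(\eta)\lesssim j^C$. Finally, alternate (9) with local elliptic regularity. On blocks of every type this gives $\|\eta\|_{H^m(A_j)}\lesssim_m2^{C_mj}$.

*Near a centre.* Suppose that $\phi\in H^s$ there. Initially $s=1$. For the harmonics with $k\Omega_0\ne\lambda$, the multipliers $(k\Omega-\lambda)^{-1}$ are uniformly smooth on a small disc. That part of $\eta$ is therefore in $H^s$.

If $k\Omega_0=\lambda$ for some $k$, then for a radial cutoff $\chi$,
$$(-\nabla\cdot a\nabla+\kappa r^{-2}\Pi_k)(\chi\phi)\in\dot H^{-1}\cap\dot H^s .$$
Take $\chi$ with small support and rescale to the unit disc. We may then extend $a$ so that $a-a(0)$ is compactly supported and small in $C^3$.

Since $\kappa>3$, we have $\nu>2+\gamma$ for some $\gamma\in(0,1)$. For $1\le s\le1+\gamma$, Lemma 2 shows that the Neumann series around $P_0$ converges both in $\dot H^1$ and in $\dot H^1\cap\dot H^{s+2}$. By uniqueness in $\dot H^1$, we get $r^{-2}\Pi_k(\chi\phi)\in H^s$.

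In either case $\eta\in H^s$ and $\phi\in H^{s+2}$ near the centre. Apply this with $s=1$ and then with $s=1+\gamma$. The fractional Hardy inequality gives $r^{-\gamma}\nabla\eta\in L^2$.

Thus $\eta$ and $e$ are strongly admissible. Summing (5) gives $W_\lambda(\phi,g)=(e,g)$. Hence $\phi=-Ge$, $Se=\lambda\eta$, and $\mathcal Le=\lambda VL\eta=\lambda e$. ∎

**Lemma 5.** *In case (B), the eigenfunctions of $\mathcal L$ span a finite-dimensional space. Let $e_1,\dots,e_n$ be a $Q$-orthogonal basis of eigenfunctions. In both cases (A) and (B), the operators*
$$\mathcal A(z)f=\big(R_zf,\ W_z(f,Se_1),\dots,W_z(f,Se_n)\big)\in\mathcal H\oplus\mathbb C^n$$
*are bounded below, uniformly in $\operatorname{Im}z\ge0$.*

*Proof.* By Lemma 3, $\ker R_\lambda$ contains no infinite orthonormal sequence. Suppose there were eigenfunctions $e^{(m)}$ with distinct eigenvalues and $\|Ge^{(m)}\|=1$. Lemmas 3 and 4 would give an eigenfunction $e$ with $(e^{(m)},Se)\to Q(e)\ne0$ along a subsequence. This contradicts $Q$-orthogonality.

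If the lower bound fails, Lemma 3 gives a mode $\phi$ with $W_z(\phi,Se_l)=0$ for all $l$. This is excluded in case (A). In case (B), $\phi=-Ge$ with $Q(e,e_l)=0$ for all $l$, which is impossible. ∎

## 5. Decay up to logarithms

### 5.1 Reduction to a Volterra equation

The operator $R_0=1+GV\Pi$ is injective and differs from the identity by a compact operator, so it is invertible. Define $\phi_\infty$ by
$$R_0(\phi_\infty,g)=(\nabla\phi(0),\nabla g)+(\Pi w(0),g).$$
Put $w_1=\Pi(w(0)-V\phi_\infty)$. Then $\phi(0)-\phi_\infty=-Gw_1$, so $\phi_\infty\in H^2$. Also
$$\Delta\phi_\infty-V\phi_\infty=(1-\Pi)(w(0)-V\phi_\infty)\in\ker L.$$
Thus $v_\infty=\nabla^\perp\phi_\infty$ is steady.

Subtract from $w_1$ its $Q$-orthogonal projection onto the $e_l$, and call the result $w_0$. This function is admissible, and it is strongly admissible if $v(0)\in H^3$. From now on $w(t)=e^{-it\mathcal L}w_0$ and $\phi=-Gw$, so that $\tilde v=\nabla^\perp\phi$ and $(w(t),Se_l)=0$.

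Duhamel's formula reads
$$w(t)=e^{-itL}w_0+i\int_0^te^{-i(t-s)L}LV\phi(s)\,ds. \tag{10}$$
Apply $G$ to it, and also pair it with each $Se_l$. This gives an equation in $\mathcal H\oplus\mathbb C^n$:
$$\iota\phi+K*\phi=F,\qquad\iota f=(f,0). \tag{11}$$
Its components are
$$\begin{aligned}K^0(s)f&=iGe^{-isL}LVf,& F^0(s)&=-Ge^{-isL}w_0,\\ K^l(s)f&=i(e^{-isL}LVf,Se_l),& F^l(s)&=-(e^{-isL}w_0,Se_l).\end{aligned}$$
We extend $\phi$, $K$ and $F$ by zero to negative times.

By Lemma 1, $K$ and $F$ are $O(\langle s\rangle^{-1})$. With $\hat K(z)=\int e^{izs}K(s)\,ds$, we have $\iota+\hat K=\mathcal A$.

In case (B), $\phi$ is bounded because $Q$ is conserved. In case (A), $R_z$ is uniformly bounded below and is invertible for large $|z|$. By connectedness it is invertible for all $\operatorname{Im}z>0$. The Paley–Wiener theorem then shows that $1+K*$ is invertible on $L^2(\mathbb R_+;\mathcal H)$, so $\phi\in L^2$.

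### 5.2 An inversion lemma

**Lemma 6.** *Let $\iota$ and $K(s)$ be bounded operators between two Hilbert spaces, with $K$ strongly continuous for $s\ge0$ and $\|K(s)\|\lesssim\langle s\rangle^{-1}$. Assume that $\hat K$ satisfies (4) and that $\mathcal A=\iota+\hat K$ is uniformly bounded below.*

*Let $\phi$ be continuous on $[0,\infty)$, with $e^{-\epsilon s}\phi\in L^2$ for every $\epsilon>0$. If $F=\iota\phi+K*\phi$ satisfies $\|F(s)\|\le\langle s\rangle^{-a}$ with $0<a\le1$, then*
$$\|\phi(t)\|\lesssim\langle t\rangle^{-a}\lg^5t .$$

*Proof.* Fix $t$, put $\epsilon=\langle t\rangle^{-1}$, and write $f_\epsilon=e^{-\epsilon s}f$. Let $\mathcal B(\lambda)$ be the left inverse $(\mathcal A^*\mathcal A)^{-1}\mathcal A^*$ at $\lambda+i\epsilon$. It depends in a Lipschitz way on $\mathcal A$. So $\mathcal N=\mathcal B-\mathcal B(\infty)$ has norm in $L^2(d\lambda)$, and for $0<h\le1$,
$$\Big(\int\|\mathcal N(\lambda+h)-\mathcal N(\lambda)\|^2d\lambda\Big)^{1/2}\lesssim\min(h^{1/2},h\epsilon^{-1/2})\lg t .$$
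For $h\le\epsilon$ this follows directly from (4). For $h>\epsilon$, integrate $\hat K'$ up to height $h$, across, and down again.

We now use Bernstein's argument. For a unit vector $g$, Plancherel's theorem bounds the $L^1$ norm of the inverse Fourier transform of $\mathcal Ng$ on $|s|\sim2^m$ by
$$C\min\big(1,(2^m\epsilon)^{-1/2}\big)\lg t.$$
Its full $L^1$ norm is therefore $O(\lg^2t)$. The same holds for $\mathcal N^*g$.

It follows that the multiplier $\mathcal B$ has norm $O(\lg^2t)$ on $L^1$, by considering step functions. It has the same bound in the $L^\infty$ norm on $L^2\cap L^\infty$, by pairing with $g$. In particular, $\|\phi_\epsilon\|_{L^1}\lesssim\langle t\rangle^{1-a}\lg^3t$. Next,
$$\iota(\langle s\rangle\phi)+K*(\langle s\rangle\phi)=b,\qquad b:=\langle s\rangle F-(sK)*\phi . \tag{12}$$
Since $sK$ is bounded, $\|b_\epsilon\|_{L^\infty}\lesssim\langle t\rangle^{1-a}\lg^3t$. Apply $\mathcal B$ and evaluate at $s=t$. ∎

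Taking $a=1$ proves part 2 of the theorem.

## 6. Minimal escape velocity and the sharp rate

Assume now that $w_0$ is strongly admissible. We prove $\|\phi(t)\|\lesssim\langle t\rangle^{-1}$. Part 1 then follows from the uniform boundedness principle.

### Step 1. A weight at the centres

Let $\rho=\min(1,\max(r,r_1)/r_0)$ near each centre and $\rho=1$ elsewhere, with $r_0$ fixed and $0<r_1<r_0$. Define $J_\gamma f=f$ outside the discs $r<r_0$. Inside them, set
$$\Pi J_\gamma f=\rho^{-\gamma}\Pi f,\qquad\partial_r(J_\gamma f)_0=\rho^{-\gamma}\partial_rf_0 .$$
Then $J_\gamma^{-1}=J_{-\gamma}$ and $\nabla J_\gamma f=\rho^{-\gamma}(\nabla f-\gamma\,\Pi f\,\nabla\log\rho)$. Poincaré's inequality on circles gives, uniformly in $r_1$,
$$(\nabla J_{-\gamma}f,\nabla J_\gamma g)=(\nabla f,\nabla g)+O(\gamma)\|f\|\|g\|.$$

Test the first component of (11) with $J_\gamma g$. Since $\rho$ commutes with $L$, the function $J_\gamma\phi$ solves (11) with three changes:

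- $\iota$ is perturbed by $O(\gamma)$;
- $w_0$ is replaced by $\rho^{-\gamma}w_0$;
- $Se_l$ is replaced by $\rho^\gamma Se_l$.

As $\gamma\to0$, $\|(\rho^\gamma-1)Se_l\|_{\rm ad}\to0$ uniformly in $r_1$. So the lower bound of Lemma 5 persists for a small fixed $\gamma>0$. Apply Lemmas 1 and 6, and let $r_1\to0$. With $\|f\|_*=\|\rho^{-\gamma}\nabla f\|_{L^2}$, we obtain
$$\|\phi(t)\|_*\lesssim\langle t\rangle^{-1}\lg^5t,\qquad\|K^0(s)f\|_*\lesssim\langle s\rangle^{-1}\|f\|_*,\qquad\|F^0(s)\|_*\lesssim\langle s\rangle^{-1}. \tag{13}$$

### Step 2. Pieces

Subdivide each wall block dyadically, according to the distance $2^{-j}$ to the wall. A *piece* is a pair $\alpha=(j,k)$. Its *sign* is that of $k$, and its *size* is $2^j|k|$. Define $K_\alpha$ and $F^0_\alpha$ by inserting $\chi_j\Pi_k$ next to $e^{-isL}$. For a sum over any set of pieces of size at least $\Lambda$,
$$\Big\|\sum K_\alpha(s)f\Big\|\lesssim\frac{\min(\|f\|,\Lambda^{-c}\|f\|_*)}{\langle s\rangle},\qquad\Big\|\sum F^0_\alpha(s)\Big\|\lesssim\frac{\Lambda^{-c}}{\langle s\rangle}. \tag{14}$$

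Away from walls this follows from (6) and (7), because the weight gains $2^{-\gamma j}$ on centre blocks. At a wall, $p$ vanishes on the boundary. Its $j$th dyadic part therefore contributes at most
$$C\langle s\rangle^{-1}2^{-j/2}\big(|k|\|p\|_2+\|p'\|_2\big)\lesssim\langle s\rangle^{-1}(2^j|k|)^{-1/2}d_{0k}.$$

We write $\lessapprox$ for a bound up to a fixed power of the sizes of the pieces involved. On a piece, each derivative of the cutoffs and coordinate changes is $\lessapprox1$.

### Step 3. Minimal escape velocity

Use $y=\Omega$ as the transverse coordinate, with Fourier transform $\mathcal F$ and dual variable $\xi$. For $\alpha=(j,k)$ put
$$\xi_{\rm in}=(\xi\operatorname{sgn}k)_+,\qquad\xi_{\rm out}=(-\xi\operatorname{sgn}k)_+,\qquad|f|_{\alpha,p}=\|\langle\xi_{\rm in}\rangle^p\mathcal F(\chi_jf_k)\|_2 .$$
By Peetre's inequality, multiplication by a $C_c^\infty$ function is bounded for these weights.

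Let $a_s=ikyVe^{-isky}\chi_jf_k$. Transport moves $\xi$ to $\xi'=\xi-ks$, and $s\le\xi_{\rm in}+\xi'_{\rm out}$ for $s\ge0$. This gives the minimal velocity estimate
$$\|\langle\xi_{\rm out}\rangle^{-p}\mathcal Fa_s\|_2\lessapprox\langle s\rangle^{-p}|f|_{\alpha,p},\qquad p=1,2. \tag{15}$$

To pass (15) through $G$, let $q=(1-\partial_y^2)^{-1}a_s$. Take a cutoff $\tilde\chi(y)$, supported inside the cell and equal to $1$ on $\operatorname{supp}\chi_j$, and set
$$\Phi=|\nabla\Omega|^{-2}\tilde\chi\,q\,e^{ik\theta}.$$
Then $-\Delta\Phi=a_se^{ik\theta}+h_1q'+h_0q$, with smooth compactly supported $h_0,h_1$. Elliptic regularity gives, modulo constants,
$$\|K^0_\alpha(s)f-\Phi\|_{H^{3-p}}\lessapprox\|a_s\|_{H^{-p}},\qquad p=1,2.$$
Every angular harmonic of $\Phi$ is a smooth multiple of $q$. Also $Se_l$ is $H^2$ on each block. Therefore (15) implies, for any piece $\beta$,
$$\|K_\alpha(s)f\|\lessapprox\langle s\rangle^{-1}|f|_{\alpha,1}, \tag{16}$$
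$$|K^0_\alpha(s)f|_{\beta,0}+|K^l_\alpha(s)f|\lessapprox\langle s\rangle^{-2}|f|_{\alpha,2}. \tag{17}$$
If $\alpha$ and $\beta$ have the same sign, the inequality $\langle\xi_{\rm in}\rangle^{3-p}\langle\xi\rangle^{-2}\le\langle\xi_{\rm out}\rangle^{-p}$ also gives
$$|K^0_\alpha(s)f|_{\beta,3-p}\lessapprox\langle s\rangle^{-p}|f|_{\alpha,p},\qquad p=1,2. \tag{18}$$
The same estimates hold for $F^0_\alpha$, with $f=w_0$ and $|w_0|_{\alpha,2}\lessapprox1$.

### Step 4. Opposite signs are nonresonant

On a piece of size in $[2^m,2^{m+1})$ we have $c/(m+1)\le|k|\Omega\le C2^m$. Choose a Schwartz function $\omega_\alpha(s)$ that depends only on $m$ and the sign of $\alpha$. We require $\hat\omega_\alpha$ to equal $1$ near these values of $k\Omega$ and to be supported in the corresponding half-line. Taking $\hat\omega_\alpha$ to be a sum of $O(m+1)$ dyadic bumps gives
$$\int\langle s\rangle^N|\omega_\alpha|\,ds\lesssim_N(m+1)^{N+1}.$$

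Call a kernel *negligible* if, for every $N$, it maps $|\cdot|_{\alpha,0}$ to $H^2\oplus\mathbb C^n$ with norm $\lessapprox\langle s\rangle^{-N}$. The identity
$$\big(\omega*1_{s\ge0}e^{-i\lambda s}\big)(t)=e^{-i\lambda t}\int_{-\infty}^te^{i\lambda s}\omega(s)\,ds$$
shows that $K_\alpha-\omega_\alpha*K_\alpha$ is negligible. It also shows that $\omega_\beta*K_\alpha$ is negligible when the signs differ. Differentiating the identity in $\lambda$ gives the same statements for $sK_\alpha$.

Put
$$[f]_{\alpha,p}(t)=|f(t)|_{\alpha,0}+|(\omega_\alpha*f)(t)|_{\alpha,p}.$$
Write $\tilde O(t^{-1})$ for a quantity that is $\lessapprox\langle t\rangle^{-1}\lg^Ct$ on $\mathbb R$. For $f$ supported in $t\ge0$ we claim
$$\begin{aligned}\|f\|=\tilde O(t^{-1})&\ \Longrightarrow\ [K^0_\alpha*f]_{\beta,2}=\tilde O(t^{-1}),\\ [f]_{\alpha,2}=\tilde O(t^{-1})&\ \Longrightarrow\ [(sK^0_\alpha)*f]_{\beta,1}+|(sK^l_\alpha)*f|=\tilde O(t^{-1}).\end{aligned} \tag{19}$$

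For the first line, use (16) for the term without $\omega_\beta$. For the term with $\omega_\beta$, use (18) with $p=1$ if the signs agree, and negligibility if they differ.

For the second line, replace $f$ by $\omega_\alpha*f$, at the cost of a negligible kernel. Then argue in the same way, using (17) and (18) with $p=2$. The same reasoning gives
$$[F^0_\alpha]_{\beta,2}+[\langle s\rangle F^0_\alpha]_{\beta,1}=\tilde O(t^{-1}). \tag{20}$$

### Step 5. The Born expansion

We claim that the function $b=(b^0,b^1,\dots,b^n)$ of (12) satisfies
$$\|b^0\|_*\lesssim\lg^Ct,\qquad[b^0]_{\beta,1}\lessapprox\langle t\rangle^{-c},\qquad b^l=c_le^{-i\lambda_lt}+O(\langle t\rangle^{-c})\ \ (t\ge0), \tag{21}$$
for some constants $c_l\in\mathbb C$. The first bound follows from (13).

Let a subscript $\Lambda$ denote the sum over pieces of size less than $\Lambda$. By (11), (13) and (14),
$$\phi=F^0_\Lambda-K^0_\Lambda*\phi+O(\Lambda^{-c}\langle t\rangle^{-1}\lg^Ct).$$
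Using (14) again, we get
$$(sK)*\phi=(sK_\Lambda)*(F^0_\Lambda-K^0_\Lambda*\phi)+O(\Lambda^{-c}\lg^Ct),\qquad\langle s\rangle F^0=\langle s\rangle F^0_\Lambda+O(\Lambda^{-c}).$$
Hence (19) and (20) give, for every $\Lambda\ge1$,
$$[b^0]_{\beta,1}+|(sK^l)*\phi|\lessapprox\big(\Lambda^C\langle t\rangle^{-1}+\Lambda^{-c}\big)\lg^Ct .$$
Choose $\Lambda$ to be a small power of $\langle t\rangle$.

It remains to treat $sF^l$, for which we return to the unrefined blocks. A block not meeting a wall contributes $O(\min(2^{-cj},2^{Cj}/s))$, by one or two integrations by parts. These contributions sum to $O(s^{-c})$.

On a wall block both $w_0$ and $Se_l$ are $H^2$. Two integrations by parts leave the first boundary terms and an error $O(1/s)$. By Lemma 4, $(Se_l)_k$ vanishes on the wall unless $k\Omega=\lambda_l$ there. So the boundary terms add up to $c_le^{-i\lambda_ls}$. This proves (21).

### Step 6. Summing the pieces

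We next show that
$$\|K*b^0\|\lesssim\langle t\rangle^{-c},\qquad\|K*(\langle s\rangle^{-1}b^0)\|\lesssim\langle t\rangle^{-1}. \tag{22}$$

Let $f=\langle s\rangle^{-a}b^0$ with $a\in\{0,1\}$. By (21),
$$\|f\|_*\lesssim\langle s\rangle^{-a}\lg^Cs,\qquad [f]_{\alpha,1}\lessapprox\langle s\rangle^{-a-c}.$$
For $a=1$ we have used that commuting $\omega_\alpha*$ with $\langle s\rangle^{-1}$ produces an error $\lessapprox\langle s\rangle^{-2}\lg^Cs$.

Let $K_m$ be the sum of the pieces of one sign with size in $[2^m,2^{m+1})$, and let $\omega_m$ be their common function from Step 4. Write
$$K_m*f=K_m*(\omega_m*f)+(K_m-\omega_m*K_m)*f .$$
Estimate each convolution integrand in two ways: first by (14), and then by (16) or negligibility. Both integrands are at most
$$\frac{C}{\langle t-s\rangle\langle s\rangle^{a}}\min\big(2^{-cm}\lg^Cs,\ 2^{Cm}\langle s\rangle^{-c}\big)\lesssim\frac{2^{-c'm}}{\langle t-s\rangle\langle s\rangle^{a+c'}}$$
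for some $c'>0$. Integrating in $s$ and summing over $m$ and both signs proves (22).

### Step 7. Conclusion

Let $\Phi_l(t)=-e^{-i\lambda_lt}Ge_l$ for $t\ge0$. Formula (10) for this solution, together with Lemma 1, gives
$$\Phi_l+K^0*\Phi_l=O(\langle t\rangle^{-1}),\qquad K^{l'}*\Phi_l=e^{-i\lambda_lt}Q(e_l,e_{l'})+O(\langle t\rangle^{-1}). \tag{23}$$
Define $\Psi$ by
$$\langle t\rangle\phi=b^0+\sum_l\frac{c_l}{Q(e_l)}\Phi_l+\Psi .$$
By (12) and (21)–(23), $\iota\Psi+K*\Psi=O(\langle t\rangle^{-c})$. Lemma 6 gives $\Psi=O(\langle t\rangle^{-c})$, with a smaller $c$.

Insert this decomposition into the right side of $\phi=F^0-K^0*\phi$. The contribution of $b^0$ is $O(\langle t\rangle^{-1})$ by (22). So is that of $\Psi$, because $\langle s\rangle^{-1}*\langle s\rangle^{-1-c}\lesssim\langle t\rangle^{-1}$.

For the remaining terms, put $U(t)=e^{i\lambda_lt}(\Phi_l+K^0*\Phi_l)(t)$, which is $O(\langle t\rangle^{-1})$ by (23). Then
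$$e^{i\lambda_lt}K^0*(\langle s\rangle^{-1}\Phi_l)=\int_0^t\frac{U'(t-s)}{1+s}\,ds=U(t)-\frac{U(0)}{1+t}-\int_0^t\frac{U(t-s)}{(1+s)^2}\,ds=O(\langle t\rangle^{-1}).$$
This proves part 1. ∎

## 7. Scattering and the lower bound

We use a Kato smoothing estimate. Let $I\subset[R,2R]$ be an interval, with $R\ge2$. The $k$th harmonic of $\int_Ie^{isL}LV\phi\,ds$ equals $k\Omega V$ times the time Fourier transform of $1_I\phi_k(\cdot,\sigma)$, evaluated at $\lambda=k\Omega(\sigma)$.

Bound this transform by its supremum in $\sigma$ at fixed $\lambda$, and change the integration variable from $\sigma$ to $\lambda$. The inequality $|A_j|\|f_k\|_\infty^2\lesssim n_{jk}(f)^2/|k|$ and Plancherel's theorem give
$$\Big\|\int_Ie^{isL}LV\phi\,ds\Big\|_{L^2(A_j)}^2\lesssim\delta_j^{-1}\int_IN_j(\phi(s))^2ds .$$

By part 2, the regular blocks, the centre blocks, and the separatrix blocks with $j\le C_1\log R$ contribute $O(R^{-1/2}\lg^CR)$ to the norm. The other blocks have total area $O(R^{-cC_1})$, and (10) gives $\|\nabla\phi(s)\|_{L^4}\lesssim\|w(s)\|_{L^2}\lesssim\langle s\rangle$. For large $C_1$ they contribute $O(R^{-1})$. Summing over dyadic $R$ shows that $e^{itL}w(t)$ converges in $L^2$ to some $w_+$. This is part 3.

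Suppose that $w_+=0$. In case (B), conservation of $Q$ gives $w\equiv0$. In case (A), $w(t)=-i\int_t^\infty e^{i(s-t)L}LV\phi(s)\,ds$, and hence
$$\phi(t)+\int_t^\infty K(s-t)^*\phi(s)\,ds=0 .$$
So $\phi$ is in the kernel of the adjoint of the invertible operator $1+K*$ on $L^2(\mathbb R_+;\mathcal H)$. Again $w\equiv0$.

If $w_+\ne0$, choose a smooth $g$, compactly supported inside a cell, with $(w_+,g)\ne0$. Then
$$|(w(t),e^{-itL}g)|\le\|\phi(t)\|\,\|\nabla e^{-itL}g\|_{L^2}\lesssim\langle t\rangle\|\phi(t)\|,$$
and the left side tends to $|(w_+,g)|$. This proves part 4 and completes the proof of the theorem. ∎

## 8. Examples

Below, $\mathbf K(m)$ is the complete elliptic integral with parameter $m$. It has positive derivative, and $\mathbf K(m)=\frac\pi2(1+m/4+O(m^2))$.

**Vortices with no symmetry.** Let $\psi$ be the first Dirichlet eigenfunction of a simply connected domain, with eigenvalue $\mu_1$. Then $V=-\mu_1$ and $Q\le0$, with equality only on multiples of $\psi$. Since $\psi\perp E$, the flow is Arnold-stable.

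In the unit disc, $\Omega$ is proportional to $J_1(\sqrt{\mu_1}\,r)/r$, where $J_1$ is the Bessel function. So (H1) and (H2) hold, with $\kappa=8$. These conditions and $\kappa>3$ persist under small smooth deformations. Hence (B) applies in every domain smoothly close to a disc.

**Taylor–Green vortices.** Let $\psi=\sin ax\,\sin by$ with $a,b>0$, on its period torus. Consider stream functions odd in both variables, which describe flow in a rectangular box. The operators $L,\Pi,G,R_z$ preserve this class, and so does $J_\gamma$ if the charts are chosen symmetrically. The proof therefore applies within the class.

In this class $\psi$ is the first eigenfunction, so $Q<0$ on $E\setminus\{0\}$. Direct integration gives
$$T=\frac4{ab}\mathbf K(1-\psi^2),\qquad\kappa=4\Big(\frac ab+\frac ba\Big)\ge8 .$$
Thus the theorem holds for every aspect ratio.

**Kelvin–Stuart cat's eyes.** Let $\psi=\log H$ with $H=\cosh y-\varepsilon\cos x$ and $0<\varepsilon<1$. Take $M=\{H\le H_*\}$ in the $2\pi$-periodic cylinder, for any $H_*>1+\varepsilon$. Then $\Delta\psi=(1-\varepsilon^2)H^{-2}$ and $V=-2\Delta\psi$.

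Put $m=(H^2-(1-\varepsilon)^2)/(4\varepsilon)$. The substitution $s=\cos x$ in $T=H\oint|dx/\sinh y|$ gives
$$T=\frac{4H}{\sqrt\varepsilon}\mathbf K(m)\ \text{ inside the eye},\qquad T=\frac{2H}{\sqrt{\varepsilon m}}\mathbf K(1/m)\ \text{ outside}.$$
The first expression has positive derivative in $H$ and the second has negative derivative, so (H2) holds. Expanding at the centre gives
$$\kappa=\frac{32\sqrt\varepsilon\,(1+\varepsilon)}{1+6\varepsilon+\varepsilon^2},$$
which exceeds $3$ for $1/100\le\varepsilon<1$.

For stability we use the spherical structure exploited in [LLZ]. With $\zeta=e^{ix-y}$,
$$\Delta\psi\,(dx^2+dy^2)=\frac{4(1-\varepsilon^2)|d\zeta|^2}{(|\zeta-\varepsilon|^2+1-\varepsilon^2)^2}$$
is the metric of the unit sphere. Extend a nonconstant $f\in\mathcal H$ by constants across the two walls. The spherical Poincaré inequality gives
$$\int_M|V||f-f_{\rm av}|^2<\|f\|^2,$$
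where $f_{\rm av}$ is the spherical mean. The inequality is strict because a first spherical harmonic is not constant on an open set.

Take $f=Gw$ with $0\ne w\in E$, and apply Cauchy–Schwarz to $\|f\|^2=(w,f-f_{\rm av})$. This gives $Q(w)<0$. So (B) holds for all $1/100\le\varepsilon<1$ and all $H_*>1+\varepsilon$.

**Flows with no modes.** Between two confocal ellipses, the harmonic elliptic coordinate $\psi>0$ has no critical points, and its period is proportional to $\cosh2\psi$. For any smooth $f$ and small $\tau$, consider the nearby solution of $\Delta\psi=\tau f(\psi)$ with the same boundary values. It satisfies (H1) and (H2), and the proof of Lemma 1 gives $\sup_z\|W_z\|=O(\tau)$. So (A) holds, even if $V$ changes sign.
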